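\documentclass{article}
\usepackage{theorem}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{probl}[thm]{Problem}
{\theorembodyfont{\rmfamily}
  \newtheorem{defn}[thm]{Definition}
  \newtheorem{exa}[thm]{Example}
}

\newcommand{\proof}{\par\noindent{\sl Proof: \/}}
\newcommand{\proofof}[1]{\par\noindent{\sl Proof of #1: \/}}
\newcommand{\proofend}{~\rule{2mm}{3mm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Cell}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Var}{Var}
\De\mathstrut\relax
\DeclareMathOperator{\Cov}{Cov}
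\DeclareMathOperator{\HD}{HD}

\begin{document}

\title{Weak $\eps$--Nets and the Dimension of Finite Point Sets.\\
Polynomial Lower Bounds from Bent Lattices.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that weak $\eps$--nets for convex sets cannot always have
near-linear size. Some point sets require $\Omega(\eps^{-3/2})$ points in
$\R^3$, $\Omega(\eps^{-2})$ points in $\R^4$, and
$\Omega(\eps^{-\sqrt{2d}+5/2})$ points in $\R^d$.
We also improve the lower bound in the plane, and answer a question of
Elekes on refining line arrangements.
\end{abstract}

\section{Introduction}

\subsection{The known bounds for weak $\eps$--nets}

Let $P\subset\R^d$ be finite and let $0<\eps\le1$. A set $W\subset\R^d$ is a
\emph{weak $\eps$--net\/} for $P$ if it meets $\conv S$ whenever $S\subset P$
and $|S|\ge\eps|P|$. Denote by $f_d(\eps)$ the least number such that
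every finite $P\subset\R^d$ has a weak $\eps$--net of at most that size.
Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that it is finite,
and the bound $\eps^{-d}\log^{O(1)}(1/\eps)$ followed in \cite{CEGGSW,MW}.
The best estimates known to us are these.

\begin{prop}[Bukh--Matou\v{s}ek--Nivasch; Rubin]
\label{KnownProp}
For fixed $d\ge2$ and $\gamma>0$,
\[
f_d(\eps)=\Omega\Bigl(\frac1\eps\log^{d-1}\frac1\eps\Bigr)
\qquad\text{and}\qquad
f_d(\eps)=O\bigl(\eps^{-\alpha_d-\gamma}\bigr),
\]
where $\alpha_2=3/2$, $\alpha_3=2.558$, and $\alpha_d=d-1/2$ for $d\ge4$.
\end{prop}
\proof see \cite{BMN} for the lower bound and \cite{Rubin2,RubinD} for the
upper bounds.
\smallskip

The central question of the subject is whether $f_d(\eps)$ is nearly linear
in $1/\eps$, as the lower bound suggests. It is so for some special sets,
such as planar sets in convex position \cite{AKNSS}.
Matou\v{s}ek \cite{Mat} showed that $f_d(1/50)$ grows at least like
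$e^{\sqrt{d/2}}$, but this does not concern the dependence on $\eps$.

We answer the question in the negative for every $d\ge3$, and show that the
exponent of $1/\eps$ must tend to infinity with the dimension.

\subsection{Bent lattices}

Elekes \cite{El} calls a set of $N$ points in $\R^k$ \emph{proper
$k$--dimensional\/} if $O(N^{1/k})$ hyperplanes separate all its points.
He bounds the number of rich lines of such sets for $k=3$, and his extremal
examples are cube lattices. Lattices also turn out to be difficult for weak
nets, once they are placed suitably in another space.

\begin{defn}
A \emph{bent lattice\/} is the one-to-one image of a box in $\Z^k$ under a
polynomial map $\R^k\to\R^d$ of degree two.
\end{defn}

A single point can pierce many rich lines of a lattice. After bending,
these lines become convex polygons. A point which lies deep in one of them
lies deep in few others. A point near a vertex may lie in many polygons, but
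we can avoid it by giving up that vertex.

Quadratic liftings of lines and slabs were used by Erickson \cite{Er} and
Afshani \cite{Af} for lower bounds in halfspace range searching.
High-dimensional lattices, projected to the plane, were used by Alon
\cite{Alon} for $\eps$--nets with respect to lines. We borrow both ideas.

\subsection{The main result}

Throughout, $[n]=\{1,\ldots,n\}$, and implicit constants may depend on $d$.

\begin{thm}
\label{MainThm}
As $\eps\to0$, we have
\begin{enumerate}[(i)]
\item
in three dimensions,
\[
f_3(\eps)=\Omega\bigl(\eps^{-3/2}\bigr);
\]
\item
for every integer $k\ge2$ and every $d\ge(k^2+3k-2)/2$,
\[
f_d(\eps)=\Omega\bigl(\eps^{-k}\bigr);
\]
\item
in the plane,
\[
f_2(\eps)=\Omega\biggl(\frac1\eps
\Bigl(\frac{\log(1/\eps)}{\log\log(1/\eps)}\Bigr)^{2}\biggr).
\]
\end{enumerate}
The bounds in (i) and (ii) hold even for point sets which are in both convex
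and general position.
\end{thm}

Thus the exponent is at least $2$ in $\R^4$, at least $3$ in $\R^8$, and
greater than $\sqrt{2d}-5/2$ in general. The set which proves (ii) comes from
a proper $k$--dimensional lattice, so the exponent is exactly its dimension in
the sense of Elekes. In both (i) and (ii), every net has at least a constant
times $|P|$ points. Since $P$ is a net for itself, the analysis of these
examples is tight.

Section~\ref{ExaSect} describes the lattices, Section~\ref{DepthSect} collects
the tools (ending with the Main Lemma~\ref{MainLemma}), and
Theorem~\ref{MainThm} is proved in Section~\ref{ProofSect}.

\subsection{The $(p,q)$ problem of Hadwiger and Debrunner}

Let $p\ge q\ge d+1$. Consider finite families of compact convex sets in $\R^d$
(repetitions allowed) in which among any $p$ members some $q$ have a common
point. Alon and Kleitman \cite{AK} proved that a bounded number of points
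pierces every such family. The least such number is denoted by $\HD_d(p,q)$.

Keller and Smorodinsky \cite{KS} obtained lower bounds of the form
$p^{1+\Omega(1/q)}$ in the plane. From three dimensions on, we get exponents
which do not deteriorate with $q$.

\begin{cor}
We have $\HD_3(p,q)=\Omega((p/q)^{3/2})$, and $\HD_d(p,q)=\Omega((p/q)^k)$
whenever $k\ge2$ and $d\ge(k^2+3k-2)/2$.
\end{cor}
\proof
We use the well-known inequality $\HD_d(p,q)\ge f_d(q/p)$. To see it, take the
hulls of all $S\subset P$ with $|S|\ge(q/p)|P|$. Among any $p$ of these, some
$q$ share a point of $P$, by averaging. A set which pierces them all is a weak
$(q/p)$--net.\proofend

\subsection{Elekes's refinement problem}

For a cell $\Cell$ of a line arrangement $\A(H)$, let $B_\varrho(\Cell)$ be the
set of cells separated from $\Cell$ by at most $\varrho$ lines.
Elekes \cite[Problem 3.4]{El} asked whether any simple arrangement of $n$ lines
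can be extended by $O(\sqrt n)$ lines so that
$\sum_\Cell|B_\varrho(\Cell)|^2=O(\varrho^4n^2)$.

This is a piercing problem too, since the new lines have to cut the large
cells. A bent lattice shows that the answer is no: already for $\varrho=2$, a
linear number of new lines may be necessary.

\begin{thm}
\label{RefineThm}
There are absolute constants $c,C>0$ with the following property.
For every perfect square $n$ there is a simple arrangement $\A(H)$ of $n$ lines
such that, if $1\le t\le n$ and $H^+$ is obtained from $H$ by adding at most
$n/t$ lines, then
\[
\sum_{\Cell\in\A(H^+)}|B_2(\Cell)|^2\ \ge\ n^2(c\log t-C).
\]
\end{thm}
The proof is in Section~\ref{RefineSect}.

\section{Lattice examples}
\label{ExaSect}

The first example is Elekes's extremal configuration for the
Szemer\'edi--Trotter theorem \cite{ElSurvey}.

\begin{exa}
\label{LineExa}
Let $P_0=[L]\times[2L^2]$. Each of the $L^3$ lines
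\[
y=ax+b,\qquad a\in[L],\quad b\in[L^2],
\]
contains exactly $L$ points of $P_0$, one for each $x\in[L]$.
No point of the plane lies on more than $L$ of these lines.
\end{exa}

In the second one we round arbitrary real hyperplanes to the lattice.

\begin{exa}
\label{PlaneExa}
Let $n=k-1\ge1$ and $P_0=[T]^n\times[kT]$.
For real parameters $a\in[0,1]^n$ and $b\in(0,T]$, put
\[
S(a,b)=\bigl\{\bigl(x,\lceil\ip ax+b\rceil\bigr)\ ;\ x\in[T]^n\bigr\}.
\]
As $0<\ip ax+b\le kT$, this is a subset of $P_0$. It has $T^n=|P_0|/(kT)$
points.
\end{exa}

For the planar bound we need a lattice whose dimension grows.

\begin{exa}
\label{TrackExa}
Let $r\ge3$, $s=\binom r2$ and $K=r^2\ge2s$. Put $P_0=[2K]^r$ and $N=|P_0|$.
For $i<j$ and $z\in P_0$ with $z_i\le K$ and $z_j=1$, we call the set
\[
\{z+t(e_i+e_j)\ ;\ t=0,1,\ldots,K-1\}\subset P_0
\]
a \emph{track}. There are $K(2K)^{r-2}=N/(4K)$ tracks in each of the $s$
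directions. Different tracks span different lines, because $z$ is the only
point of its line with $z_j=1$.
\end{exa}

The last example is a dual form of the rich lines of a square lattice
(compare \cite[Section 2]{El}).

\begin{exa}
\label{CentreExa}
Let $H_0$ consist of the $M^2$ lines $y=ax+b$ with $a,b\in[M]$.
For coprime integers $1\le j\le p\le M/8$, and for $a\in[p]$ and
$b\in[\lfloor M/2\rfloor]$, we call
\[
\bigl(-j/p,\ b-aj/p\bigr)
\]
a \emph{centre of order $p$}.
These points are distinct, since for given $j$ and $p$ the second coordinate
determines $a$ modulo $p$.
Such a centre lies on the lines with coefficients $(a+ip,b+ij)$, where
$0\le i\le M/(2p)$. Hence it lies on at least $M/(2p)\ge4$ lines of $H_0$.
\end{exa}

\section{Depth in bent lattices}
\label{DepthSect}

\subsection{Depth and variance}

For a finite $S\subset\R^d$ and $w\in\R^d$, the \emph{depth\/} $\dep(w,S)$ is
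the least number of points to be deleted from $S$ so that $w$ is not in the
convex hull of the rest. (This is the usual halfspace depth.)
It is zero if $w\notin\conv S$.

We regard a convex combination as the expectation of a random point.
In a bent lattice, the quadratic coordinates record second moments of that
random point. The next lemma turns this information into a bound on the depth.

\begin{lem}
\label{BoxLem}
Let $\xi$ be a random vector with finitely many values in $\Z^n$ and with mean
$m$. Let $u_1,\ldots,u_n$ be an orthonormal eigenbasis of its covariance
matrix, with eigenvalues $\sigma_1^2,\ldots,\sigma_n^2$, where $\sigma_i\ge0$.
Then $\xi$ lies with positive probability in the box
\[
R=\bigl\{x\in\R^n\ ;\ |\ip{x-m}{u_i}|\le\sqrt n\,\sigma_i
\text{ for all } i\bigr\},
\]
and
\[
|R\cap\Z^n|\le\prod_{i=1}^n\sqrt n\,(2\sigma_i+1).
\]
\end{lem}
\proof
If $\sigma_i=0$, then $\ip{\xi-m}{u_i}=0$ almost surely.
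The sum of $\ip{\xi-m}{u_i}^2/\sigma_i^2$ over the other indices has
expectation at most $n$. Therefore it is at most $n$ with positive
probability, and then $\xi\in R$.

The open unit cubes centred at the points of $R\cap\Z^n$ are disjoint, and they
lie in a box with sides $2\sqrt n\,\sigma_i+\sqrt n$. Comparing volumes gives
the second assertion.\proofend

\subsection{Generic projections}

The following is the analogue, for a union of flats, of Mather's bound on the
fibres of a generic projection \cite{Mather}. We include a proof.

\begin{lem}
\label{ProjLem}
Let $V_1,\ldots,V_m$ be affine subspaces of $\R^D$, each of dimension $d-1$.
Every affine map $\pi:\R^D\to\R^d$ outside a nowhere dense set of maps has the
following properties:
\begin{enumerate}[(a)]
\item it is injective on each $V_i$;
\item no point has more than $d$ preimages in $V_1\cup\ldots\cup V_m$.
\end{enumerate}
\end{lem}
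\proof
Property (a) fails only on a proper algebraic subset of the space of maps.
Fix indices $i_0,\ldots,i_d$, and consider the maps satisfying (a) for which
some distinct points $w_j\in V_{i_j}$ ($0\le j\le d$) have a common image $w$.
These maps form a semialgebraic set, so it suffices to show that this set has
empty interior.

Suppose it does not. A semialgebraic family of nonempty sets has a
semialgebraic choice function, and a semialgebraic function on an open set is
continuously differentiable on a smaller open set \cite[Chapters 6--7]{vdD}.
So, on some open set of maps, $w_0,\ldots,w_d$ and $w$ can be chosen as
differentiable functions of $\pi$.

Fix $\pi$ in this set, with linear part $\pi'$, and let $\nu_j\ne0$ be a normal
vector of the hyperplane $\pi(V_{i_j})$. Differentiating $\pi(w_j)=w$ in the
direction of an arbitrary affine map $\theta:\R^D\to\R^d$, we get
\[
\theta(w_j)+\pi'(\dot w_j)=\dot w .
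\]
As $\dot w_j$ is parallel to $V_{i_j}$, it follows that
\begin{equation}
\label{NormalEq}
\ip{\nu_j}{\theta(w_j)}=\ip{\nu_j}{\dot w}\qquad(0\le j\le d).
\end{equation}

The $d+1$ vectors $\nu_j$ are linearly dependent. Take a minimal dependent
subfamily, indexed by $J$. Then $|J|\ge2$, and there is a relation
$\sum_{j\in J}c_j\nu_j=0$, unique up to a scalar, with all $c_j\ne0$.
By (\ref{NormalEq}),
\[
\sum_{j\in J}c_j\ip{\nu_j}{\theta(w_j)}=0\qquad\text{for every }\theta.
\]
Apply this to $\theta(x)=g(x)e$, where $g:\R^D\to\R$ is affine and $e\in\R^d$
is arbitrary. We obtain $\sum_{j\in J}c_jg(w_j)\nu_j=0$.
By uniqueness of the relation, $g(w_j)$ is the same for all $j\in J$.
This holds for every $g$, so the points $w_j$ with $j\in J$ coincide, a
contradiction.\proofend

\subsection{Perturbations}

\begin{lem}
\label{PertLem}
If every weak $\eps$--net of $P$ has at least $t$ points, then the same is true
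after any sufficiently small displacement of the points of $P$.
\end{lem}
\proof
Otherwise there are sets $P_i\to P$, with $|P_i|=|P|$, which have weak
$\eps$--nets $W_i\subset\conv P_i$ of a fixed size less than $t$.
A subsequence of the $W_i$ converges to a set $W$. For every $S\subset P$, the
hulls of the corresponding subsets of the $P_i$ converge to $\conv S$.
Hence $W$ is a weak $\eps$--net of $P$ with fewer than $t$ points.\proofend

\subsection{Avoiding a net}

All three parts of Theorem~\ref{MainThm} rest on the following averaging
argument.

\begin{lem}[Main Lemma]
\label{MainLemma}
Let $S$ be a random $K$--element subset of $P\subset\R^d$, with an arbitrary
distribution. Assume that
\[
\E\dep(w,S)\le\Delta\qquad\text{for every }w\in\R^d.
\]
If $\eps\le K/(2|P|)$, then every weak $\eps$--net of $P$ has at least
$K/(2\Delta)$ points.
\end{lem}
\proof
Let $W$ be such a net. For each $w\in W$, delete $\dep(w,S)$ points of $S$ so
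that $w$ is outside the hull of the remaining ones. The hull of the points which
survive all these deletions misses $W$. So fewer than $\eps|P|\le K/2$ points
survive, and
\[
\sum_{w\in W}\dep(w,S)>K/2
\]
for every $S$. Taking expectations, we get $|W|\Delta\ge K/2$.\proofend
\end{document_placeholder_removed}
\section{Proof of the Main Theorem~\ref{MainThm}}
\label{ProofSect}

In each part we bend one of the lattices of Section~\ref{ExaSect} and estimate
the average depth of an arbitrary point.
\medskip

\proofof{part (i)}
Take Example~\ref{LineExa} with $L=\lfloor(4\eps)^{-1/2}\rfloor$, and first map
it to $\R^5$ by
\[
v(x,y)=(x,\ x^2,\ y,\ xy,\ y^2).
\]
For a line $\ell$ of the example, with equation $y=ax+b$, the parabola
$v(\ell)$ spans the plane
\[
V_\ell=\bigl\{(x,\ X,\ ax+b,\ aX+bx,\ a^2X+2abx+b^2)\ ;\ x,X\in\R\bigr\}.
\]
Write $S_\ell=v(P_0\cap\ell)$. We claim that every
$w=(x,X,y,Y,Z)\in\R^5$ satisfies
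\begin{equation}
\label{FiveEq}
\sum_\ell\dep(w,S_\ell)\le L .
\end{equation}
Only those $\ell$ contribute for which $w\in V_\ell$, and for these
\[
ax+b=y,\qquad aX+bx=Y.
\]
If $X\ne x^2$, this system has a single solution $(a,b)$. So at most one line
contributes, and its contribution is at most $|S_\ell|=L$.

If $X=x^2$, then at most $L$ lines contribute, since all of them pass through
$(x,y)$. In any convex combination of points of $S_\ell$ which equals $w$, the
first coordinate has mean $x$ and variance $X-x^2=0$. Thus deleting the one
point of $S_\ell$ with first coordinate $x$ is enough, and each contribution is
at most $1$. This proves (\ref{FiveEq}).

Now apply Lemma~\ref{ProjLem} to the planes $V_\ell$, with $d=3$.
We may choose $\pi$ arbitrarily close to the linear map which sends $v(x,y)$ to
$(x,y,x^2+y^2)$. Then $\pi\circ v$ is injective on $P_0$, and
$P=\pi(v(P_0))$ is in convex position.

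Let $w\in\R^3$. As $\pi$ is injective on $V_\ell$, the depth of $w$ in
$\pi(S_\ell)$ equals the depth in $S_\ell$ of its preimage in $V_\ell$, and it
is zero if there is no such preimage. Altogether $w$ has at most three
preimages in the planes $V_\ell$. By (\ref{FiveEq}),
\[
\sum_\ell\dep\bigl(w,\pi(S_\ell)\bigr)\le3L .
\]
Choose $\ell$ uniformly from the $L^3$ lines, and use the Main Lemma with $K=L$
and $\Delta=3/L^2$. It applies because $\eps\le1/(4L^2)=K/(2|P|)$.
Hence every weak $\eps$--net of $P$ has at least
\[
L^3/6=\Omega(\eps^{-3/2})
\]
points. Finally, Lemma~\ref{PertLem} lets us move $P$ into general position,
and a small displacement preserves convex position.\proofend
\bigskip

\proofof{(ii)}
Take Example~\ref{PlaneExa} with $T=\lfloor1/(2k\eps)\rfloor$ and $n=k-1$.
For $x\in\R^n$ and $y\in\R$, define
\[
v(x,y)=\bigl(x,\ (x_ix_j)_{i\le j},\ y,\ yx\bigr).
\]
The number of coordinates is
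\[
d_0=n+\frac{n(n+1)}2+1+n=\frac{k^2+3k-2}2 .
\]
Put $P=v(P_0)$ and $S=v(S(a,b))$, where $(a,b)$ is uniformly distributed in
$[0,1]^n\times(0,T]$.

Fix $w\in\conv P$; other points have depth zero. Whenever $w=\E\,v(\xi,\eta)$
for a random point $(\xi,\eta)$ of $P_0$, the coordinates of $w$ determine
\[
m=\E\xi,\qquad m'=\E\eta,\qquad g=\E(\eta\xi)-m'm,
\]
as well as the covariance matrix $\Gamma$ of $\xi$. Fix an orthonormal
eigenbasis $u_i$ of $\Gamma$, with eigenvalues $\sigma_i^2$, and let $R$ be the
box of Lemma~\ref{BoxLem}. All these objects depend on $w$ only.
\smallskip

First we bound the depth. By Lemma~\ref{BoxLem}, every convex combination
which equals $w$ uses a point $v(x,y)$ with $x\in R$. The set $S(a,b)$ has just
one point for each $x$. Deleting those with $x\in R$ shows that
\begin{equation}
\label{DepthEq}
\dep(w,S)\le\prod_{i=1}^n\sqrt n\,(2\sigma_i+1).
\end{equation}

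Next we bound the probability that $w\in\conv S$. In that event we can take
$(\xi,\eta)$ with values in $S(a,b)$, so that
\[
\eta=\ip a\xi+b+\zeta,\qquad 0\le\zeta<1 .
\]
Taking the covariance with $\ip\xi{u_i}$, and using the Cauchy--Schwarz
inequality and $\Var\zeta\le1/4$, we find that
\[
\bigl|\ip g{u_i}-\sigma_i^2\ip a{u_i}\bigr|
=\bigl|\Cov\bigl(\ip\xi{u_i},\zeta\bigr)\bigr|\le\sigma_i/2 .
\]
If $\sigma_i>0$, this confines $\ip a{u_i}$ to an interval of length
$1/\sigma_i$ which depends only on $w$. In any case $\ip a{u_i}$ lies in the
projection of the unit cube, an interval of length at most $\sqrt n$.
Moreover, $0\le m'-\ip am-b<1$, so for each $a$ the possible values of $b$ lie
in an interval of length $1$. Since the $u_i$ are orthonormal,
\begin{equation}
\label{ProbEq}
\Pr(w\in\conv S)\le\frac1T\prod_{i=1}^n\min\bigl\{\sqrt n,\ 1/\sigma_i\bigr\},
\end{equation}
where $1/0=\infty$.
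\smallskip

When we multiply (\ref{DepthEq}) by (\ref{ProbEq}), the variances cancel:
\[
\sqrt n\,(2\sigma_i+1)\min\bigl\{\sqrt n,\ 1/\sigma_i\bigr\}
\le2\sqrt n+n\le3n .
\]
Therefore $\E\dep(w,S)\le(3n)^n/T$ for every $w$. We use the Main Lemma with
$K=T^n$, which is allowed since $\eps\le1/(2kT)=K/(2|P|)$.
Every weak $\eps$--net of $P$ has at least
\[
\frac{T^k}{2(3n)^n}=\Omega(\eps^{-k})
\]
points. The same holds if $P$ is regarded as a subset of $\R^d$ with
$d\ge d_0$, because net points outside $\R^{d_0}$ are useless.

To obtain convex position, replace the coordinate $x_1^2$ by
$x_1^2+\delta y^2$, with $\delta>0$ small enough for Lemma~\ref{PertLem}.
For each $(x',y')\in P_0$, the expression $|x-x'|^2+\delta(y-y')^2$ is an affine
function of the new coordinates, and $(x',y')$ is its only minimum.
So every point is now a vertex of the hull. One more small displacement gives
general position.\proofend
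\bigskip

\proofof{(iii)}
Here the polygons cannot be put in different planes. We give them widely
different thicknesses instead.

Take Example~\ref{TrackExa}, and apply Lemma~\ref{ProjLem} with $d=2$ to the
lines spanned by the tracks. We may choose the map
$\pi=(\lambda,\mu):\R^r\to\R^2$ so that, in addition, $\lambda$ is injective on
$P_0$ and the $s$ directions are mapped to directions of distinct slopes.
Indeed, these conditions hold on an open dense set of maps.

For a small $\delta>0$, let the numbers $\delta_{ij}$ ($i<j$) be
$\delta,\delta^2,\ldots,\delta^s$ in some fixed order. Define
\[
v(z)=\Bigl(\lambda(z),\ \mu(z)+\sum_{i<j}\delta_{ij}z_iz_j\Bigr),
\qquad P=v(P_0).
\]
Until the end of the Claim below, $r$ and $\pi$ are fixed, and the asymptotic
notation refers to $\delta\to0$.

Let $\ell$ be a track with points $z(t)=z+t(e_i+e_j)$. Put
$\delta_\ell=\delta_{ij}$ and $S_\ell=v(\ell)$. The first coordinate of
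$v(z(t))$ is a nonconstant affine function of $t$. The second one is
$\delta_\ell t^2$ plus an affine function of $t$. So $v$ maps the line of $\ell$
onto the graph of a quadratic polynomial $p_\ell$. As $\delta\to0$, the
coefficients of $p_\ell$ tend to those of the linear function whose graph
contains $\pi(\ell)$.

Suppose that $w=(x,y)\in\conv S_\ell$, say $w=\E\,v(z(\tau))$, where $\tau$ takes
values in $\{0,\ldots,K-1\}$. Then
\begin{equation}
\label{HeightEq}
x=\lambda\bigl(z(\E\tau)\bigr),\qquad y-p_\ell(x)=\delta_\ell\Var\tau .
\end{equation}
Thus $w$ and $\ell$ determine the mean and the variance of $\tau$, and the
variance is at most $K^2$. We say that $w$ is \emph{deep\/} in $\ell$ if
$\Var\tau\ge1$. If $w$ is not deep, then Lemma~\ref{BoxLem} with $n=1$ gives
$\dep(w,S_\ell)\le3$.
\medskip

\noindent{\bf Claim.} {\sl If $\delta$ is small enough, then every point lies in
$\conv S_\ell$ for at most $2s$ tracks $\ell$, and is deep in at most four.}
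\medskip

Suppose not. Then, along a sequence $\delta\to0$, there are points
$w=w(\delta)$ which violate the same assertion with the same collection of
tracks. For each of these tracks let $c_\ell=z(\E\tau)$, as in
(\ref{HeightEq}). Passing to a subsequence, we may assume that $w\to w^*$ and
$c_\ell\to c_\ell^*$, where $c_\ell^*$ lies on the line of $\ell$.
Since $w=\pi(c_\ell)+O(\delta)$, we have $\pi(c_\ell^*)=w^*$.
By the choice of $\pi$, there are at most two distinct points $c_\ell^*$.
Each of them lies on at most one line in each direction. So the collection has
at most $2s$ tracks, and the first assertion is not violated.

Hence $w=(x,y)$ is deep in five tracks. Three of these have the same limit point
$c^*$, and so they have different directions. Index them by $1,2,3$ in such a
way that $\delta_1=o(\delta_2)$ and $\delta_2=o(\delta_3)$.
Put $x^*=\lambda(c^*)$, so that $x\to x^*$. The graphs of $p_1,p_2,p_3$ all pass
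through $v(c^*)$, and their limiting slopes $\kappa_1,\kappa_2,\kappa_3$ are
distinct. Therefore
\begin{equation}
\label{SlopeEq}
p_i(x)-p_j(x)=(x-x^*)\bigl(\kappa_i-\kappa_j+o(1)\bigr).
\end{equation}
By (\ref{HeightEq}) we also have
\[
\delta_i\le y-p_i(x)\le K^2\delta_i\qquad(i=1,2,3).
\]
The cases $i=1,2$ give $p_1(x)-p_2(x)=O(\delta_2)$, and then (\ref{SlopeEq})
gives $x-x^*=O(\delta_2)$. Using (\ref{SlopeEq}) again,
\[
\delta_3\le y-p_3(x)=\bigl(y-p_1(x)\bigr)+\bigl(p_1(x)-p_3(x)\bigr)
=O(\delta_2).
\]
This contradiction proves the Claim.
\medskip

Fix such a $\delta$. For every $w\in\R^2$,
\[
\sum_\ell\dep(w,S_\ell)\le4K+3\cdot2s\le7K .
\]
Choose $\ell$ uniformly from the $sN/(4K)$ tracks, and put
\[
\eps_r=\frac K{2N}=\frac1{4(2r^2)^{r-1}} .
\]
By the Main Lemma, every weak $\eps_r$--net of $P$ has at least
\[
\frac1{14}\cdot\frac{sN}{4K}=\frac s{112\,\eps_r}
\]
points.

For an arbitrary small $\eps$, let $r$ be the largest integer with
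$\eps_r\ge\eps$. Then $r=\Omega\bigl(\log(1/\eps)/\log\log(1/\eps)\bigr)$.
Take $\lfloor\eps_r/\eps\rfloor$ translates of $P$ with pairwise disjoint
convex hulls. A weak $\eps$--net of their union contains a weak $\eps_r$--net of
each translate, inside the hull of that translate. Consequently
\[
f_2(\eps)\ge\Bigl\lfloor\frac{\eps_r}\eps\Bigr\rfloor\frac s{112\,\eps_r}
\ge\frac1{224\,\eps}\binom r2.\proofend
\]

\section{Proof of Theorem~\ref{RefineThm}}
\label{RefineSect}

Turning rich points into large cells by a perturbation is a familiar device
(see \cite{EW}). We need it for points of all multiplicities at the same time.

Let $n=M^2$ and take Example~\ref{CentreExa}. Around the centres draw disjoint
closed discs, so small that
\begin{enumerate}[(a)]
\item a line of $H_0$ meets a disc only if it passes through its centre;
\item if any line meets several discs, then their centres are collinear.
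\end{enumerate}
Replace each line $y=ax+b$ of $H_0$ by $y=ax+b-\delta a^2$, where $\delta>0$ is
small. Consider a centre which lies on $k$ lines of $H_0$, with slopes
$a_1<\ldots<a_k$. In coordinates with origin at this centre, the new lines are
$Y=a_iX-\delta a_i^2$. They are tangent to the parabola $Y=X^2/(4\delta)$, so
their upper envelope has $k-1$ vertices.

For small $\delta$ these vertices lie inside the disc, and no other line meets
the disc. Both properties survive a further small perturbation which makes the
arrangement simple. Let $H$ be the resulting set of lines.
\medskip

Now let $H^+$ arise from $H$ by adding at most $n/t$ lines, and put
$p_0=M/\sqrt t\ge1$. Give a centre of order $p$ the weight $(M/p)^3$ if
$p\ge p_0$, and weight $0$ otherwise. For Euler's function $\phi$ we have
$\sum_{p\le x}\phi(p)/p^2=(6/\pi^2)\log x+O(1)$. Hence the total weight is
\[
\Bigl\lfloor\frac M2\Bigr\rfloor M^3\sum_{p_0\le p\le M/8}\frac{\phi(p)}{p^2}
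\ \ge\ M^4(c_1\log t-C_1),
\]
with absolute constants $c_1,C_1>0$.

The centres on a vertical line belong to a single fraction $j/p$. Their weight
is at most $M^4/p_0^2=tM^2$. Any other line contains at most one centre for each
fraction, and the weight of these is at most
\[
\sum_{p\ge p_0}p\,(M/p)^3\le2M^3/p_0\le2tM^2 .
\]
By (b), the discs met by the added lines have total weight at most $2M^4$.
We call the remaining discs \emph{intact}.
\medskip

Let $m(\Cell)$ be the number of sides of a cell $\Cell\in\A(H^+)$.
If the centre of an intact disc lies on $k$ lines of $H_0$, then the $k-1$
vertices found above belong to a single cell. If one cell arises in this way
from discs with multiplicities $k_1,k_2,\ldots$, then
$m(\Cell)-1\ge\sum_i(k_i-2)$, because the discs are disjoint.
For a centre of order $p$ we have $k-2\ge k/2\ge M/(4p)$. It follows that
\begin{equation}
\label{CubeEq}
\sum_\Cell\bigl(m(\Cell)-1\bigr)^3\ \ge\ \frac{M^4}{64}\,(c_1\log t-C_1-2).
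\end{equation}

Finally, write $\Cell\sim\Cell'$ if the two cells share a side.
A cell is determined by its position relative to each line, so two cells at
distance two have at most two common neighbours. Therefore
\[
|B_2(\Cell')|\ge\frac12\sum_{\Cell\sim\Cell'}\bigl(m(\Cell)-1\bigr).
\]
Squaring and summing over $\Cell'$, we obtain
\[
\sum_{\Cell'}|B_2(\Cell')|^2
\ge\frac14\sum_{\Cell'}\sum_{\Cell\sim\Cell'}\bigl(m(\Cell)-1\bigr)^2
\ge\frac14\sum_\Cell\bigl(m(\Cell)-1\bigr)^3 .
\]
Together with (\ref{CubeEq}), this proves the theorem.\proofend

\section*{Concluding remarks}

Theorem~\ref{MainThm} does not determine the exponent of $f_d$ in any dimension.
For large $d$ it now lies between roughly $\sqrt{2d}$ and $d$. The square root
appears because part (ii) records a whole covariance matrix.

\begin{probl}
Is $f_d(\eps)=O\bigl(\eps^{-C\sqrt d}\bigr)$ for an absolute constant $C$, or
does the exponent grow faster than $\sqrt d$?
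\end{probl}

The plane is the only dimension left in which near-linear nets may exist.
Part (iii) uses one thickness for each monomial $z_iz_j$, and there are only
polylogarithmically many of these.

\begin{probl}
Is $f_2(\eps)=O(\eps^{-1-\gamma})$ for every $\gamma>0$?
\end{probl}

\end{document}
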